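\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathrm{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\mf}{\mathfrak}
\newcommand{\tiG}{\tilde{G}}

\title{Semisimple characters and wild inertia:\\ Classical groups and their quaternionic inner forms}
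\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article we carry the classification of self-dual semisimple characters over to the Galois side. Let $G$ be a $p$-adic classical group or a quaternionic inner form of one, with $p$ odd. We prove a ramification theorem for $G$: the endo-classes in a representation give the restriction of its Langlands parameter to wild inertia. For quasi-split $G$ in characteristic zero we further show that the Witt types correspond to values of the character of the component group. This proves the wild local Langlands conjecture of Kurinczuk, Skodlerack and Stevens for these groups, up to the outer automorphism in the even orthogonal case.
\end{abstract}

\section{Introduction}

Semisimple characters describe the wild part of a smooth representation. For $\GL_m(F)$ this is made precise by the ramification theorem of Bushnell and Henniart~\cite{BH1}: the endo-class of a cuspidal representation corresponds to the restriction of its Langlands parameter to the wild inertia group $\cP$. S\'echerre--Stevens~\cite{SS} and Dotto~\cite{Do} extended this to inner forms. For classical groups in odd residue characteristic, Stevens' self-dual semisimple characters~\cite{St1} were classified up to intertwining by Kurinczuk, Skodlerack and Stevens~\cite{KSS}. Skodlerack~\cite{Sk2} obtained the classification for the quaternionic forms. The invariants are called endo-parameters, and they are now known to index the $\overline{\mathbb Z}[1/p]$-blocks~\cite{HKSS1}. It is conjectured in the introduction of~\cite{KSS} that they correspond to the restrictions of enhanced Langlands parameters to $\cP$.

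Let $(V,h)$ be an $\epsilon$-hermitian space over $F$ or over the non-split quaternion algebra over $F$, and let $G$ be the corresponding symplectic, special orthogonal, unitary or quaternionic group. Every irreducible representation $\pi$ of $G$ contains a self-dual semisimple character. Its endo-parameter consists of two kinds of data.
\begin{itemize}
\item A multiplicity $f(c)$ for every endo-class $c$. The function $f$ is called the lift. It classifies intertwining in the ambient general linear group $\tiG$.
\item A Witt type for every self-dual $c$. The Witt types separate the $\U(h)$-intertwining classes with a given lift.
\end{itemize}
Let $\varrho_c$ be the representation of $\cP$ which Bushnell and Henniart attach to the square of $c$, and put
\[\varrho(f)=\sum_c f(c)\varrho_c+\delta\cdot\mathbf 1 .\]
Here $\delta=1$ for symplectic type, $\delta=-1$ for odd orthogonal type, and $\delta=0$ otherwise. The first result identifies the lift.

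\begin{theorem}[see \ref{thmRam}, \ref{propGlobal}, \ref{corGL}]\label{thmA}
Let $G$ be any of the groups above, possibly quaternionic. Then $\phi|_\cP\cong\varrho(f)$ in each of the following cases.
\begin{enumerate}
\item $\phi$ is a parameter whose $\gamma$-factors give the Plancherel measures of $\pi$, for example the parameter of Arthur or Mok.
\item $\pi$ is a local component of a cuspidal automorphic representation, and $\phi$ is the local parameter of a weak transfer of the latter to the general linear group.
\item $F$ has characteristic $p$, $\pi$ is cuspidal, and $\phi$ is its Genestier--Lafforgue parameter.
\end{enumerate}
\end{theorem}

The second result identifies the Witt types. Let $(\phi_\pi,\chi_\pi)$ be the enhanced parameter of $\pi$. For a non-null self-dual $c$ let $z_c$ be the element of the centralizer of $\phi_\pi$ which is $-1$ on the $\varrho_c$-part and $1$ on its complement.

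\begin{theorem}[see \ref{thmWild}]\label{thmB}
Suppose $G$ is quasi-split and $F$ has characteristic zero. The semisimple characters in two irreducible representations $\pi$ and $\pi'$ intertwine in $\U(h)$ if and only if $\phi_\pi|_\cP\cong\phi_{\pi'}|_\cP$ and $\chi_\pi(z_c)=\chi_{\pi'}(z_c)$ for all $c$.
\end{theorem}

The closest earlier result is due to Blondel, Henniart and Stevens~\cite{BHS}. They proved Theorem~\ref{thmA} for Arthur's parameters of split symplectic groups, by computing reducibility points, and they found the squaring of endo-classes. Parameters of special families of cuspidal representations are determined in~\cite{BT,Oi,Tam}. Under tameness assumptions on $p$, Dat and Fintzen~\cite{DF} parametrize blocks by wild parameters and cohomological data, starting from Yu's construction. Our results hold for every odd $p$. To our knowledge Theorem~\ref{thmA} was open in this generality for all groups other than the split symplectic ones, and Theorem~\ref{thmB} was open for those as well.

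The proofs have three steps.
\begin{itemize}
\item If a Levi subgroup contains the centralizer of the element $\beta$ of a stratum, then the Plancherel measure is the modulus of $\ad\beta$ on the unipotent radical, see Proposition~\ref{propDet}. Computing conductors from such volumes is an idea of Bushnell, Henniart and Kutzko~\cite{BHK}.
\item This gives the Swan conductors of enough twists of $\phi$ to determine $\phi|_\cP$, see Lemma~\ref{lemSep}. Compare the ultrametrics in~\cite{BH2}.
\item The function $\pi\mapsto\chi_\pi(z_c)$ defines a distribution which is an endoscopic transfer of an integral idempotent. On compact elements it is therefore supported on topologically unipotent ones, see Proposition~\ref{propSupport}. A Steinberg character then shows that the function is constant on each endo-parameter.
\end{itemize}

Theorem~\ref{thmB} uses the correspondence of Arthur and Mok, as completed in the preprints~\cite{AGIKMS,HD}, and it uses the preprints~\cite{BP2,HKSS1}. For even orthogonal groups it has the same outer ambiguity as Arthur's correspondence. For quaternionic forms we identify the lift but not the Witt types, because our argument for the latter needs endoscopic character identities. The automorphic part of Theorem~\ref{thmA} is proved in the appendix.

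\section{Semisimple characters and endo-parameters}

\subsection{Fixing notation}

Let $F|F_0$ be an extension of degree at most two of non-archimedean local fields of odd residue characteristic $p$. Let $q$ be the residue cardinality and $|\ |$ the normalized absolute value of $F$. We fix an additive character $\psi_0$ of $F_0$ of conductor $\mf p_{F_0}$ and put $\psi=\psi_0\circ\tr_{F|F_0}$.

Let $D$ be either $F$, with the generator of $\mathrm{Gal}(F|F_0)$, or, if $F=F_0$, the non-split quaternion algebra with an orthogonal anti-involution. Its degree is $d$. For an $\epsilon$-hermitian $D$-space $(V,h)$ we put $N=d\dim_DV$ and $\tiG=\GL_D(V)$. We write $\sigma$ for the involution of $\tiG$ with fixed group $\U(h)$, and $G$ for the group of rational points of the identity component of $\U(h)$. We put $\delta=1$ if $F=F_0$ and $\epsilon=-1$, we put $\delta=-1$ if $F=F_0$ and $N$ is odd, and $\delta=0$ otherwise. The standard representation of the dual group $\hat G$ has dimension $N+\delta$. Representations are smooth and complex.

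\subsection{Semisimple characters}

All strata $\Delta=[\Lambda,n,0,\beta]$ are semisimple and all semisimple characters are full. Let $V=\bigoplus_iV^i$ be the splitting of $\Delta$ into blocks, with idempotents $1^i$. We write $H=1+\mf h$ and $J=1+\mf j$ for the groups usually called $H^1(\beta,\Lambda)$ and $J^1(\beta,\Lambda)$, and $\C(\Delta)$ for the set of semisimple characters of $H$. Let $\mf h^*$ be the dual of $\mf h$ under $\psi(\mathrm{trd}(xy))$. If $\Delta$ is self-dual and $\theta\in\C(\Delta)^\sigma$, then $H_-$, $J_-$ and $\theta_-$ denote the intersections with $G$ and the restriction.

\begin{proposition}[\cite{St1} \S3, \cite{KS} \S3, \cite{MS} \S2; \cite{Sk1,Sk2,Sk3} for $D\ne F$]\label{propFacts}
Let $\theta\in\C(\Delta)$.
\begin{enumerate}
\item The lattices $\mf h$ and $\mf j$ are closed under multiplication and under multiplication by the $1^i$. Let $M$ be the stabilizer of a decomposition of $V$ into sums of blocks. Then $H$ and $J$ have Iwahori decompositions for every parabolic subgroup with Levi factor $M$, and $\theta$ is trivial on the unipotent factors.
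\item $J$ normalizes $H$ and $\theta$, the quotient $J/H$ is abelian, and the pairing $\theta([x,y])$ on it is non-degenerate.
\item The intertwining of $\theta$ is $J\tiG_\beta J$, where $\tiG_\beta$ is the centralizer of $\beta$.
\item For $i\neq j$ the map $\ad\beta$ is a bijection from $1^i\mf j1^j$ to $1^i\mf h^*1^j$.
\end{enumerate}
In the self-dual case the lattices are stable under the adjoint anti-involution, and the assertions on groups in 1--3 hold for $\theta_-$ in $G$, for $\sigma$-stable parabolic and Levi subgroups.
\end{proposition}

Assertion 4 is the off-diagonal part of the exact sequence $\mf j\to\mf h^*\to\mf b_0$ given by $\ad\beta$ and a tame corestriction, see \cite[\S3.5]{KS}. Here $\mf b_0$ is the order of $\Lambda$ in the centralizer of $\beta$. For $D\ne F$ it follows by taking Galois fixed points, since the lattices are defined by descent from the unramified quadratic extension.

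\subsection{Endo-parameters}

By an endo-class we mean an endo-class of full simple characters. The involution $\sigma$ acts on them, and the fixed ones are called self-dual. If $\theta$ has endo-class $c_i$ on $V^i$, we put $f(c_i)=d\dim_DV^i/\deg c_i$, and $f(c)=0$ for all other $c$. The function $f$ classifies $\theta$ up to intertwining in $\tiG$.

An endo-parameter $f_-=(f_1,f_2)$ attaches to every $\sigma$-orbit of endo-classes an integer $f_1\geq0$ and a Witt type $f_2$. They record the hyperbolic and the anisotropic part of the corresponding blocks, and they determine the lift $f$. Every Witt type has a trace in the Witt group of $D$.

\begin{theorem}[\cite{KSS} \S12, \cite{Sk2} \S7]\label{thmEndo}
The $\U(h)$-intertwining classes of self-dual semisimple characters are in canonical bijection with the endo-parameters for which $\sum f(c)\deg c=N$ and the traces of the Witt types add up to the class of $h$.
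\end{theorem}

We need Witt types explicitly only for $D=F$. For a self-dual $c$ one has $f(c)=2f_1(c)+\dim_{an}f_2(c)$. If $c$ is non-null, there are exactly two Witt types for each parity of $\dim_{an}$. The Witt types of the null class are the Witt classes over $F$, each being its own trace. An orbit of length two has only the hyperbolic type. The centralizer $G_\beta$ is compact if and only if $f_1=0$.

Every irreducible representation of $G$ contains a self-dual semisimple character~\cite{Da,Sk3}, and any two such characters in it intertwine. So it has an endo-parameter.

For a $D$-space $W$ let $(V',h')$ be the orthogonal sum of $V$ and the hyperbolic space $W\oplus W^*$. Its group $G'$ has the Levi subgroup $\GL_D(W)\times G$. The following is a standard consequence of the theory, cf.\ \cite[\S8]{Da}.

\begin{lemma}\label{lemGlue}
Let $\theta\in\C(\Delta)^\sigma$, and let $\theta_W$ be a simple character on $W$ of endo-class $c$, with $c\ne\sigma c$ and $f(c)=0$. There are a self-dual stratum $\Delta'$ on $V'$, having $W$ and $W^*$ as blocks, and $\theta'\in\C(\Delta')^\sigma$, such that $\theta'_-$ restricts to $\theta_W^2\otimes\theta_-$ on $\GL_D(W)\times G$.
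\end{lemma}

\begin{proof}
Add the orbit $\{c,\sigma c\}$, with multiplicity $d\dim_DW/\deg c$, to the endo-parameter of $\theta_-$. By Theorem~\ref{thmEndo} the result is attained by some $\theta''\in\C(\Delta'')^\sigma$ on $V'$. By Witt's theorem we can assume that its blocks for $c$ and $\sigma c$ are $W$ and $W^*$. Its restrictions to $W$ and $V$ are endo-equivalent to $\theta_W$ and $\theta$.

By diagonalization (\cite[\S6.3]{Sk2}, and \cite{KSS} over $F$) we can choose the strata of $\theta_W$ and $\theta$, the latter self-dual, such that their elements have the minimal polynomials of $\beta''|_W$ and $\beta''|_V$, and such that the characters are transfers of those restrictions. After rescaling the lattice sequences, let $\Delta'$ be the self-dual direct sum of these two strata and the dual of the first. It is semisimple, because $\beta'$ and $\beta''$ have the same minimal polynomial. Let $\theta'$ be the transfer of $\theta''$ to $\Delta'$. Transfer commutes with $\sigma$ and with restriction to sums of blocks, so $\theta'$ is $\sigma$-fixed and restricts to $\theta_W$ and $\theta$. Finally $g\in\GL_D(W)$ embeds into $G'$ as $g\,\sigma(g)$, which gives the square.
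\end{proof}

\subsection{Wild inertia}

The Weil groups $\cW_F$ and $\cW_{F_0}$ have the same wild inertia group $\cP$. Let $\cP^u$, $u>0$, be the upper ramification groups of $F$. Their union is dense in $\cP$. The Swan conductor of a virtual representation $\xi$ of $\cP$ is
\[\sw(\xi)=\int_0^\infty(\dim\xi-\dim\xi^{\cP^u})\,du .\]
For a cuspidal irreducible representation $\tau$ of $\GL_m(D)$ let $\phi_\tau$ be the parameter of its Jacquet--Langlands transfer.

\begin{theorem}[\cite{BH1} \S6, \cite{SS}, \cite{Do}]\label{thmBH}
There is a bijection from the endo-classes to the $\cW_F$-orbits of irreducible representations of $\cP$ with the following properties. The sum over the orbit of $c$ has dimension $\deg c$. If $\tau$ has endo-class $c$, then $\phi_\tau|_\cP$ is a multiple of this sum.
\end{theorem}

If $\theta$ is a semisimple character for $\beta$, then $\theta^2$ is one for $2\beta$. This induces a permutation $c\mapsto c^2$ of the endo-classes which commutes with $\sigma$, see~\cite{BHS}. We denote by $\varrho_c$ the sum over the orbit attached to $c^2$, and we define $\varrho(f)$ as in the introduction. Let $w\in\cW_{F_0}$ induce the generator of $\mathrm{Gal}(F|F_0)$. The correspondence for $\GL_m(F)$ respects contragredients, Galois conjugation and depth. Hence
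\begin{equation}\label{eqDual}
\varrho_{\sigma c}={}^w\varrho_c^\vee,\qquad q^{\sw(\varrho_c)}=|\mathrm N_{F[\beta]|F}(\beta)|,
\end{equation}
where in the second formula $c$ is non-null and defined by $\beta$.

\section{Plancherel measures}

\subsection{A volume formula}

Let $\cG$ be a connected reductive $p$-adic group with opposite parabolic subgroups $Q=MU$ and $\bar Q=M\bar U$, and fix Haar measures on $U$ and $\bar U$. Let $\varsigma$ be an irreducible representation and $\chi$ an unramified character of $M$. The standard intertwining operators
\[\mathcal A:i_Q(\varsigma\chi)\to i_{\bar Q}(\varsigma\chi),\qquad \bar{\mathcal A}:i_{\bar Q}(\varsigma\chi)\to i_Q(\varsigma\chi)\]
are rational in $\chi$. Each is given on an open cone by a convergent integral, over $\bar U$ and over $U$ respectively. The Plancherel measure is defined by $\bar{\mathcal A}\mathcal A=\mu(\varsigma\chi)^{-1}$, see \cite[IV.1, IV.3]{Wa}. For a subgroup $K$ we write $K_U=K\cap U$, and so on.

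\begin{lemma}\label{lemVol}
Let $H\subseteq J$ be compact open subgroups of $\cG$ with Iwahori decompositions. Let $\theta$ be a character of $H$ which is trivial on $H_U$ and $H_{\bar U}$, satisfies \ref{propFacts}(2), and has its intertwining in $JMJ$. If $\varsigma$ contains $\theta|_{H_M}$, then for all $\chi$
\[\mu(\varsigma\chi)^{-1}=\vol(H_U)\vol(J_{\bar U}).\]
\end{lemma}

\begin{proof}
Put $K=J_{\bar U}H=J_{\bar U}H_MH_U$. Then $\theta$ extends to a character $\lambda$ of $K$ which is trivial on $J_{\bar U}$.

Step 1: An element $u\in U$ which intertwines $\lambda$ lies in $H_U$. Indeed, $u$ intertwines $\theta$, so $u\in JMJ\subseteq J_U\bar QJ_U$. Since $U\cap\bar Q=1$, we get $u\in J_U$. So $u$ normalizes $K$ and $\lambda$, and $\theta([u,x])=1$ for $x\in J_{\bar U}$. The same holds for $x\in J_MJ_U$, because then $[u,x]\in H_U$. Non-degeneracy gives $u\in H$.

Step 2: Take $v\ne0$ in $\varsigma$ on which $H_M$ acts by $\theta$. Let $\Phi\in i_Q(\varsigma\chi)$ have support $QK$ and satisfy $\Phi(k)=\lambda(k)v$ for $k\in K$. Then $\Psi=\mathcal A\Phi$ is $\lambda$-isotypic. Since $QK\cap\bar U=J_{\bar U}$, we have $\Psi(1)=\vol(J_{\bar U})v$ on the cone of $\mathcal A$, and so everywhere by rationality. Now take $\chi$ in the cone of $\bar{\mathcal A}$, outside the poles of $\mathcal A$. Then
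\begin{equation}\label{eqInt}
\mu(\varsigma\chi)^{-1}v=\int_U\Psi(u)\,du .
\end{equation}
Let $e$ be the projector of $i_{\bar Q}(\varsigma\chi)$ onto its $\lambda$-isotypic part, and $e_M$ the projector of $\varsigma$ onto its $\theta|_{H_M}$-isotypic part. The decomposition of $K$ gives, for $u\in U$,
\[e_M\int_{H_U}\Psi(xu)\,dx=\vol(H_U)\,(e\,u\,\Psi)(1)=\vol(H_U)\,(e\,u\,e\,\Psi)(1).\]
By Step 1 this vanishes unless $u\in H_U$. We apply $e_M$ to \eqref{eqInt} and obtain $\mu(\varsigma\chi)^{-1}v=\vol(H_U)\Psi(1)$. Rationality extends the formula to all $\chi$.
\end{proof}

We use the lemma in two situations: for a general linear group with a Levi subgroup of two factors, and for $G'$ with $M=\GL_D(W)\times G$. In both, the Lie algebras $\mf u$ and $\bar{\mf u}$ are dual under $\psi(\mathrm{trd}(xy))$. We give them dual measures, which we transport to $U$ and $\bar U$ by $x\mapsto1+x+x^2/2$. For a space $Y$ on which $\ad\beta$ is invertible, $m(Y)$ denotes the factor by which $\ad\beta$ multiplies volumes.

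\begin{proposition}\label{propDet}
In these situations consider a semisimple character for $\beta$, self-dual in the case of $G'$. Suppose that the decomposition defining $M$ consists of sums of blocks, and that $\varsigma$ contains the restriction of the character to $M$. Then $\mu(\varsigma\chi)=m(\mf u)$ for all $\chi$.
\end{proposition}

\begin{proof}
The centralizer of $\beta$ lies in $M$. By Proposition~\ref{propFacts} and Lemma~\ref{lemVol} we have $\mu^{-1}=\vol(\mf h\cap\mf u)\vol(\mf j\cap\bar{\mf u})$. The lattice $\mf h$ is the sum of its block components. For $G'$ it is also the sum of its symmetric and skew parts, as $p\neq2$. So the dual of $\mf h\cap\mf u$ is $\mf h^*\cap\bar{\mf u}$, which is $\ad\beta(\mf j\cap\bar{\mf u})$ by \ref{propFacts}(4). The volumes of dual lattices have product one. Hence $\mu=m(\bar{\mf u})$, and this equals $m(\mf u)$ by duality.
\end{proof}

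\subsection{For $\GL$}

Let $\xi$ be a Weil--Deligne representation of $\cW_F$ without $\cP$-fixed vectors. Its $L$-factor is trivial and its Artin conductor is $\sw(\xi)+\dim\xi$. Since $\psi$ has conductor $\mf p_F$, we get
\begin{equation}\label{eqGamma}
\gamma(s,\xi,\psi)\gamma(-s,\xi^\vee,\bar\psi)=q^{\sw(\xi)}.
\end{equation}
For a representation of $\cW_{F_0}$ and the character $\psi_0$ the product is $q^{\sw(\xi)/[F:F_0]}$, with $\sw$ still taken over $F$. The next lemma is a form of the conductor formula of~\cite{BHK}.

\begin{lemma}\label{lemRes}
Let $\theta\in\C(\Delta)$ have endo-class $c_i$ on $V^i$. For $i\ne j$,
\[\log_q m(\Hom_D(V^j,V^i))=f(c_i)f(c_j)\sw(\varrho_{c_i}\otimes\varrho_{c_j}^\vee).\]
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the resultant of the minimal polynomials of $\beta_i$ and $\beta_j$. The reduced characteristic polynomial of $\beta_i$ is the $f(c_i)$-th power of its minimal polynomial. So the modulus in question is $|\mathcal R|^{f(c_i)f(c_j)}$.

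Put $E_i=F[\beta_i]$, and transfer the restriction of $\theta^2$ from $V^i\oplus V^j$ to the $F$-space $E_i\oplus E_j$. The two block restrictions lie in cuspidal representations $\tau_i$ and $\tau_j$ of $\GL_F(E_i)$ and $\GL_F(E_j)$. By Theorem~\ref{thmBH} their parameters restrict to $\varrho_{c_i}$ and $\varrho_{c_j}$, which are disjoint. Since $|2|=1$, Proposition~\ref{propDet} gives $\mu(\tau_i\otimes\tau_j)=|\mathcal R|$. By Shahidi's formula (\cite{Sh}, see also \cite[\S6]{BHK}) this Plancherel measure is the product \eqref{eqGamma} for $\xi=\phi_{\tau_i}\otimes\phi_{\tau_j}^\vee$.
\end{proof}

\subsection{For $G$}

For $\tau$ on $\GL_D(W)$ and $\pi$ on $G$ we put $\mu(s,\tau,\pi)=\mu(\tau|\mathrm{Nrd}|^s\otimes\pi)$, computed in $G'$. If $F\ne F_0$, let $R$ be the Asai representation of sign $(-1)^N$. If $F=F_0$, let $R=\Sym^2$ for $\delta=-1$ and $R=\wedge^2$ otherwise.

\begin{theorem}\label{thmCond}
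Let $\pi$ be an irreducible representation of $G$ whose endo-parameter has lift $f$. Let $\tau$ be cuspidal irreducible, with $\phi_\tau|_\cP$ a multiple of $\varrho_c$. If $c\ne\sigma c$ and $f(c)=0$, then
\[\log_q\mu(s,\tau,\pi)=\sw(\phi_\tau\otimes\varrho(f)^\vee)+\frac{\sw(R\circ\phi_\tau)}{[F:F_0]} .\]
\end{theorem}

\begin{proof}
The representation $\tau$ contains $\theta_W^2$ for some simple character $\theta_W$ of class $c$. By Lemma~\ref{lemGlue} and Proposition~\ref{propDet} we have $\mu=m(\mf u)$, taken with respect to $\beta'$. As a module for $\ad\beta'$,
\[\mf u\cong\Hom_D(V,W)\oplus\mf z,\]
where $\mf z$ is the space of skew elements of $\Hom_D(W^*,W)$. Put $a=\sw(\phi_\tau\otimes{}^w\phi_\tau)$ and $b=\sw(\phi_\tau)$. Lemma~\ref{lemRes} and \eqref{eqDual} give
\[\log_qm(\Hom_D(V,W))=\sw(\phi_\tau\otimes\varrho(f)^\vee)-\delta b,\qquad \log_qm(\Hom_D(W^*,W))=a .\]
It remains to show that $\log_qm(\mf z)=\sw(R\circ\phi_\tau)/[F:F_0]+\delta b$.

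Case $F\ne F_0$: Here $\Hom_F(W^*,W)=\mf z\otimes_{F_0}F$, so $\log_qm(\mf z)=a/2$. On $\cP$ the Asai representation is $\phi_\tau\otimes{}^w\phi_\tau$, and the claim follows.

Case $F=F_0$: Let $x_1,x_2,\ldots$ be the roots of the reduced characteristic polynomial of $\beta'|_W$. The eigenvalues of $\ad\beta'$ on $\Hom_D(W^*,W)$ are all the $x_i+x_j$. On $\mf z$ they are those with $i<j$ if $\epsilon=1$, and those with $i\le j$ if $\epsilon=-1$. By \eqref{eqDual} we have $\prod|2x_i|=q^b$, so $\log_qm(\mf z)=(a-\epsilon b)/2$.

The virtual representation $\Sym^2\phi_\tau-\wedge^2\phi_\tau$ has the character $g\mapsto\tr\phi_\tau(g^2)$. Squaring permutes the elements of a finite $p$-group, so this character has the same average over each $\cP^u$ as $\tr\phi_\tau$. Hence (cf.~\cite{HO})
\[\sw(\Sym^2\phi_\tau)=(a+b)/2,\qquad\sw(\wedge^2\phi_\tau)=(a-b)/2 .\]
The claim follows in each of the three cases $(\epsilon,\delta)=(-1,1),(1,0),(1,-1)$.
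\end{proof}

\section{The ramification theorem}

Let $\phi$ be a Weil--Deligne representation of $\cW_F$ of dimension $N+\delta$. We put
\[\Gamma(s,\tau,\phi)=\gamma(s,\phi_\tau\otimes\phi^\vee,\psi)\,\gamma(-s,\phi_\tau^\vee\otimes\phi,\bar\psi)\,\gamma(2s,R\circ\phi_\tau,\psi_0)\,\gamma(-2s,R\circ\phi_\tau^\vee,\bar\psi_0).\]
Langlands' formula for the Plancherel measure asks that $\mu(s,\tau,\pi)=\Gamma(s,\tau,\phi)$ for the parameter $\phi$ of $\pi$, up to a constant depending on the measures. We need less.

\begin{definition}
We call $\phi$ \emph{adapted} to $\pi$ if the following holds for every $W$ and every cuspidal irreducible $\tau$. The function $|\mu(s,\tau,\pi)/\Gamma(s,\tau,\phi)|$ of $s$ does not change when $\tau$ is twisted by $\chi_0\circ\mathrm N_{F|F_0}\circ\mathrm{Nrd}$, for any character $\chi_0$ of $F_0^\times$ of finite order.
\end{definition}

\begin{theorem}[see \cite{BHS} for split symplectic groups]\label{thmRam}
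Let $\pi$ be an irreducible representation of $G$ whose endo-parameter has lift $f$. If $\phi$ is adapted to $\pi$, then $\phi|_\cP\cong\varrho(f)$.
\end{theorem}

Theorem~\ref{thmCond} excludes all endo-classes which occur in $\pi$. The next lemma shows that this loses nothing. Let $S$ be a finite set of irreducible representations of $\cP$ which is stable under duality and under $\cW_{F_0}$. We call an irreducible representation of $\cP$ \emph{good} if it is not in $S$ and is not $\cW_{F_0}$-conjugate to its dual.

\begin{lemma}\label{lemSep}
Let $\xi$ be a virtual representation of $\cP$ of dimension zero with constituents in $S$. If $\sw(\alpha\otimes\xi^\vee)=0$ for every good $\alpha$, then $\xi=0$.
\end{lemma}

\begin{proof}
Let $e$ be odd and prime to $p$. Let $\varpi$ be an $e$-th root of a uniformizer of $F_0$, and let $T$ be the Galois closure of $F_0(\varpi)$. Let $\psi_T$ be the character of $o_T$ given by a non-trivial character of $\mathbb F_p$ and the trace of the residue field. By class field theory, $1+\varpi x\mapsto\psi_T(x)$ defines a character $\chi_e$ of $\cP$. It has slope $1/e$ over $F_0$, so it is trivial on $\cP^u$ for $u>2/e$. Its conjugates are given by $\psi_T(\zeta x)$ with $\zeta^e=1$. As $e$ is odd, none of them is $\chi_e^{-1}$.

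Let $\mathcal N$ be the common kernel of the elements of $S$. It is open in $\cP$, so $\mathcal N\cP^u=\cP$ for small $u$. For large $e$, therefore, the restriction of $\chi_e$ to $\mathcal N$ is not conjugate to its inverse, and in particular it is non-trivial. Restricting to $\mathcal N$, we see that $\alpha\chi_e$ is good for all $\alpha\in S$. By linearity $\sw(\chi_e\,\xi\otimes\xi^\vee)=0$.

The integrands defining this number and $\sw(\xi\otimes\xi^\vee)$ are bounded independently of $e$, and they agree for $u>2/e$. We let $e\to\infty$ and get
\[0=\sw(\xi\otimes\xi^\vee)=-\int_0^\infty\langle\xi,\xi\rangle_{\cP^u}\,du .\]
The integrand is non-negative and equals $\langle\xi,\xi\rangle_\cP$ for small $u$. Hence $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmRam}]
The virtual representation $\xi=\varrho(f)-\phi|_\cP$ is $\cW_F$-invariant and has dimension zero. Choose $S$ containing $\mathbf 1$ and the constituents of $\varrho(f)$ and $\phi|_\cP$. Let $\alpha$ be good. Every endo-class occurs in a cuspidal representation of some $\GL_m(D)$, so there is a cuspidal $\tau$ with $\alpha\subseteq\phi_\tau|_\cP$. Since $\alpha$ is good, Theorem~\ref{thmCond} applies to $\tau$, and neither $\phi_\tau\otimes\phi^\vee$ nor $R\circ\phi_\tau$ has $\cP$-fixed vectors. With \eqref{eqGamma} we obtain
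\begin{equation}\label{eqRatio}
\mu(s,\tau,\pi)/\Gamma(s,\tau,\phi)=q^{\sw(\phi_\tau\otimes\xi^\vee)} .
\end{equation}
Take $\chi_0$ of finite order whose slope $u$ exceeds those of $\alpha$ and of all elements of $S$. On $\cP^u$ the representation $\alpha\chi_0$ acts by a non-trivial $\cW_{F_0}$-invariant character of odd order. So $\alpha\chi_0$ is good, and \eqref{eqRatio} also holds for the twist of $\tau$. For the twist the exponent is $u\dim\phi_\tau\dim\xi=0$.

As $\phi$ is adapted, it follows that $\sw(\phi_\tau\otimes\xi^\vee)=0$. This number is a positive multiple of $\sw(\alpha\otimes\xi^\vee)$, because $\xi$ is $\cW_F$-invariant. Now Lemma~\ref{lemSep} applies.
\end{proof}

The map $f\mapsto\varrho(f)$ is injective, which gives:

\begin{corollary}
Let $\phi$ and $\phi'$ be adapted to $\pi$ and $\pi'$. The lifts of the semisimple characters in $\pi$ and $\pi'$ intertwine in $\tiG$ if and only if $\phi|_\cP\cong\phi'|_\cP$.
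\end{corollary}

Thus the $G$-intertwining classes counted in the appendix of~\cite{Sk2} are those which share a wild parameter.

\section{Witt types and component groups}

In this section $F$ has characteristic zero, $D=F$, and $G$ is quasi-split. We let $V$ vary in its Witt tower, with compatible Whittaker data.

\subsection{First definitions}

Arthur~\cite{Ar} and Mok~\cite{Mok} attach to an irreducible $\pi$ a parameter $\phi_\pi$ and a character $\chi_\pi$ of $\pi_0(S_{\phi_\pi})$, where $S_\phi$ is the centralizer of $\phi$ in $\hat G$. For even special orthogonal groups this is done up to the outer automorphism. In that case test functions are taken invariant under a fixed outer involution, and a packet $\Pi_\phi$ lists one representation from each outer orbit. For tempered $\phi$ such an orbit has as many elements as the outer orbit of the $\hat G$-class of $\phi$, see \cite[\S8.4]{Ar}.

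Let $c$ be non-null and self-dual. Let $z_c$ act on the standard representation by $-1$ on the constituents of $\phi_\pi|_\cP$ which occur in $\varrho_c$, and by $1$ on the others. No non-trivial irreducible representation of $\cP$ is self-dual, as $p$ is odd. So $\dim\varrho_c$ is even if $F=F_0$, and in all cases $z_c\in S_{\phi_\pi}$. We put
\[\varepsilon_c(\pi)=\chi_\pi(z_c).\]
For the same reason the centralizer $C$ of $\phi_\pi(\cP)$ in $\hat G$ is a product of general linear groups and at most one symplectic or special orthogonal group. In particular $C$ is connected.

The \emph{extended wild parameter} of $\pi$ in the sense of~\cite{KSS} consists of $\phi_\pi|_\cP$ and the restriction of $\chi_\pi$ to $Z(C)^{\cW_{F_0}}$. This group is generated by its identity component, $Z(\hat G)^{\cW_{F_0}}$ and the $z_c$. So the restriction amounts to the signs $\varepsilon_c(\pi)$.

\begin{theorem}\label{thmWild}
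Two irreducible representations of $G$ have the same endo-parameter if and only if their parameters have isomorphic restrictions to $\cP$ and all their signs $\varepsilon_c$ agree. Thus the Langlands correspondence induces a bijection from the $\U(h)$-intertwining classes of self-dual semisimple characters to the extended wild parameters of $G$, taken up to the outer automorphism in the even orthogonal case.
\end{theorem}

We come to the proof after some preparation. We use the following known results.

\begin{theorem}\label{thmLLC}
\begin{enumerate}
\item (\cite{Ar,Mok}) Every pair $(\phi,\chi)$ with $\chi$ trivial on $Z(\hat G)^{\cW_{F_0}}$ occurs. Langlands' formula for $\mu$ holds, so $\phi_\pi$ is adapted to $\pi$.
\item (\cite[2.2.1]{Ar}, \cite[3.2.1]{Mok}) Let $\phi$ be tempered, let $z\in S_\phi$ with $z^2=1$, and let $(G^z,\phi^z)$ be the associated endoscopic group and parameter. If $\Phi^z$ is a transfer of $\Phi\in C_c^\infty(G)$, then
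\[\sum_{\pi\in\Pi_\phi}\chi_\pi(z)\tr\pi(\Phi)=\sum_{\pi'\in\Pi_{\phi^z}}\tr\pi'(\Phi^z).\]
\item (\cite{ILM,BP1,BP2}, in the form of \cite[\S1.3]{BP2}) For a suitable Haar measure on $G$,
\[\Phi(1)=\int\sum_{\pi\in\Pi_\phi}\tr\pi(\Phi)\,d\nu_G(\phi),\qquad d\nu_G(\phi)=\frac{|\gamma^*(0,\mathrm{Ad}\circ\phi,\psi_0)|}{|\pi_0(S_\phi)|}\,d\phi .\]
The integral is over the $\hat G$-classes of tempered parameters, and $\gamma^*$ is the value at $0$ after the zero is cancelled by a power of $\zeta_{F_0}(s)$. For almost all $\phi$ the group $S_\phi^\circ$ is a torus. Near such $\phi$, unramified twisting identifies $d\phi$ with the Haar measure of mass one on the maximal compact subgroup of $S_\phi^\circ$.
\item (\cite{Moe,Xu}, see also \cite{AGIKMS}) If $\pi$ is a subquotient of the representation parabolically induced from $\tau\otimes\pi_1$, with $\pi_1$ on a smaller group of the tower, then $\varepsilon_c(\pi)=\varepsilon_c(\pi_1)$.
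\end{enumerate}
\end{theorem}

Assertion 4 is read off from M\oe glin's description of the cuspidal support. Passing to the Langlands data and then to the discrete support only restricts $\chi_\pi$. For a discrete series one repeatedly shortens a Jordan block keeping its sign, removes two blocks of equal sign belonging to one representation of $\cW_F$, or removes a block of sign $+1$. None of these steps changes $\varepsilon_c$.

\begin{theorem}[\cite{HKSS1}, Theorem 1.1]\label{thmBlocks}
The category of smooth representations of $G$ over $\mathcal O=\mathbb Z[1/p,\mu_{p^\infty}]$ is the product of the subcategories given by the endo-parameters. Parabolic induction respects these decompositions; in particular it does not change $f_2$.
\end{theorem}

For the split torus $\SO(1,1)$ this is the decomposition by characters of $1+\mf p_F$, up to inversion.

\begin{proposition}[\cite{St2} \S\S4--7, \cite{MS} Appendix; see also \cite{HKSS2}]\label{propTypes}
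Let $\eta$ be the unique irreducible representation of $J_-$ containing $\theta_-$.
\begin{enumerate}
\item Suppose $G_\beta$ is compact. Then $G_\beta J_-$ is a compact group which normalizes $\theta_-$, and $J_-$ is normal in it of index prime to $p$. Every irreducible representation of $G_\beta J_-$ containing $\theta_-$ induces irreducibly to $G$.
\item Suppose $G_\beta$ is not compact, $G\ne\SO(1,1)$, and $\theta_-$ occurs in a cuspidal representation. Then $G_\beta$ has compact centre and $\Lambda$ defines a maximal parahoric subgroup $K_\beta$ of it. So $K_\beta J_-/J_-$ is a finite reductive group with a proper parabolic subgroup. There is an extension $\kappa$ of $\eta$ to $K_\beta J_-$ such that, for an irreducible representation $\bar\pi$ of this finite group, $\kappa\otimes\bar\pi$ occurs in a cuspidal representation of $G$ only if $\bar\pi$ is cuspidal.
\end{enumerate}
\end{proposition}

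\subsection{Central idempotents}

For a connected reductive group $\cG$ over $F_0$ let $X(\cG)$ be the set of elements which lie in a compact subgroup but in no pro-$p$-subgroup. For a classical group this means that all eigenvalues are units and not all are congruent to $1$. So $X(\cG)$ is open, closed and stably invariant, and it is respected by the endoscopic matching of conjugacy classes. For the depth zero projector the next lemma is known from~\cite{BKV}.

\begin{lemma}\label{lemIntegral}
Let $e$ be an idempotent of the Bernstein centre of $\cG$ which comes from a decomposition of the category of smooth representations over $\mathcal O$. Then $(e\Phi)(1)=0$ for all $\Phi\in C_c^\infty(X(\cG))$.
\end{lemma}

\begin{proof}
By linearity we can take for $\Phi$ the characteristic function of $xK$, where $x\in X(\cG)$ normalizes the open pro-$p$-subgroup $K$. The order of the finite cyclic group $Y=\langle x\rangle K/K$ is divisible by a prime $\ell\ne p$.

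There is a discrete cocompact subgroup $\Gamma_0$ of $\cG$, see~\cite{BoH}. It is finitely generated and linear in characteristic zero, so it is residually finite and virtually torsion-free. Write $\cG=\Gamma_0\Omega$ with $\Omega$ compact. Choose a torsion-free normal subgroup $\Gamma_1$ of finite index which contains no non-trivial element of the finite set $\Gamma_0\cap\Omega\,\mathrm{supp}(e\Phi)\,\Omega^{-1}$. Then no conjugate of a non-trivial element of $\Gamma_1$ lies in $\mathrm{supp}(e\Phi)$. Hence the trace of $e\Phi$ on $C^\infty(\Gamma_1\backslash\cG)$ is $\vol(\Gamma_1\backslash\cG)\,(e\Phi)(1)$.

Let $L$ be the module of $\mathcal O$-valued functions on the finite set $\Gamma_1\backslash\cG/K$. The same trace equals $\vol(K)\tr(x|eL)$. Since $\Gamma_1$ is torsion-free, $Y$ acts freely on that set. So $L$ is free over $\mathcal O[Y]$, and its summand $eL$ is projective. The character of a projective $\overline{\mathbb Z}_\ell[Y]$-module vanishes on elements of order divisible by $\ell$. Hence $\tr(x|eL)=0$.
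\end{proof}

We now fix $c$ and the restriction $\varrho:\cP\to\hat G$ of a parameter. By \ref{thmRam}, \ref{thmBlocks} and \ref{thmLLC}(4), both $\phi_\pi|_\cP$ and $\varepsilon_c(\pi)$ are constant on Bernstein components. Let $e_\pm$ be the central idempotent which cuts out the $\pi$ with $\phi_\pi|_\cP\cong\varrho$ and $\varepsilon_c(\pi)=\pm1$.

\begin{proposition}\label{propSupport}
The distribution $Z(\Phi)=(e_+\Phi-e_-\Phi)(1)$ vanishes on $X(G)$.
\end{proposition}

\begin{proof}
Let $\mathcal L$ be the set of tempered parameters whose restriction to $\cP$ is equal to $\varrho$, and let $C$ be the centralizer of $\varrho$. The element $z=z_c$ is central in the connected group $C$. So $C$ lies in $\hat G^z$, the connected centralizer of $z$. Two elements of $\mathcal L$ differ by a cocycle with values in $C$. So the group $\hat G^z\phi(\cW_{F_0})$, and with it the endoscopic group $G^z$, does not depend on $\phi\in\mathcal L$. The group $G^z$ is a product of two quasi-split classical groups. Since $p$ is odd, the characters which enter its $L$-embedding can be chosen tame. Then $\mathcal L$ is also the set of tempered parameters of $G^z$ which restrict to $\varrho$.

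We compare the two Plancherel measures. For both groups, equivalence on $\mathcal L$ is conjugacy under $C$, and $S_\phi$ is the centralizer of $\phi$ in $C$. So $\pi_0(S_\phi)$ and $d\phi$ are the same for both. The adjoint representations differ by $\mathrm{Lie}\,\hat G/\mathrm{Lie}\,\hat G^z$. This space has no $\cP$-fixed vectors, because $C\subseteq\hat G^z$. The absolute value of its $\gamma$-factor at $0$ therefore depends only on its Swan conductor, and so only on $\varrho$. Hence $\nu_G$ is a constant multiple of $\nu_{G^z}$ on $\mathcal L/C$.

Let $e'$ be the central idempotent of $G^z$ which cuts out the representations with wild parameter $\varrho$, up to the outer automorphisms of the even orthogonal factors. By Theorem~\ref{thmRam}, applied to both factors, it is a tensor product of sums of endo-parameter idempotents. By Theorem~\ref{thmBlocks}, Lemma~\ref{lemIntegral} applies to it.

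The distribution $Z$ is invariant under the outer automorphism, so we may assume that $\Phi$ is too. The outer conjugates of $\varrho$ contribute equally to the Plancherel integrals. Writing $\sim$ for equality up to a positive constant, \ref{thmLLC}(2) and (3) give
\[Z(\Phi)\sim\int_{\mathcal L/C}\sum_{\pi\in\Pi_\phi}\chi_\pi(z)\tr\pi(\Phi)\,d\nu_G
\sim\int_{\mathcal L/C}\sum_{\pi'\in\Pi_{\phi^z}}\tr\pi'(\Phi^z)\,d\nu_{G^z}\sim(e'\Phi^z)(1).\]
If $\Phi$ is supported in $X(G)$, then the product of $\Phi^z$ with the characteristic function of $X(G^z)$ is again a transfer. For this transfer the right side vanishes by Lemma~\ref{lemIntegral}.
\end{proof}

\subsection{Signs and Witt types}

\begin{proposition}\label{propSigns}
For irreducible representations $\pi$ of the groups of the Witt tower, $\varepsilon_c(\pi)$ depends only on the part $f_2$ of the endo-parameter of $\pi$.
\end{proposition}

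\begin{proof}
Let $\pi$ contain $\theta_-$, with endo-parameter $(f_1,f_2)$, and form $Z$ with $\varrho=\phi_\pi|_\cP$. Consider an irreducible representation $\lambda$ of a compact open subgroup containing $H_-$, such that $\lambda|_{H_-}$ is a multiple of $\theta_-$. Let $\Phi_\lambda$ be the function $\overline{\tr\lambda}/\dim\lambda$, extended by zero.

By Theorem~\ref{thmRam} we have $e_+\Phi_\lambda+e_-\Phi_\lambda=\Phi_\lambda$, and $\Phi_\lambda(1)=1$. Each $e_\pm\Phi_\lambda$ is a positive multiple of a self-adjoint idempotent. Its value at $1$ is therefore non-negative, and it is zero exactly if no irreducible representation of that sign contains $\lambda$. So for $\varepsilon\in\{\pm1\}$:
\begin{equation}\label{eqPos}
Z(\Phi_\lambda)=\varepsilon\iff\text{all irreducible representations containing $\lambda$ have sign $\varepsilon$.}
\end{equation}
Suppose that the group of $\lambda$ contains $J_-$. Then $\lambda|_{J_-}$ is a multiple of $\eta$, whose character vanishes outside $H_-$. So $\Phi_\lambda$ and $\Phi_{\theta_-}$ agree on $J_-$, and Proposition~\ref{propSupport} gives
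\begin{equation}\label{eqSame}
Z(\Phi_\lambda)=Z(\Phi_{\theta_-})\quad\text{if $\tr\lambda$ is supported in $J_-\cup X(G)$.}
\end{equation}

Case 1: $f_1=0$. Then $G_\beta$ is compact. Take $\lambda$ on $G_\beta J_-$. By \ref{propTypes}(1) the condition in \eqref{eqSame} holds, and only one irreducible representation contains $\lambda$. Hence $Z(\Phi_{\theta_-})=\pm1$, and all irreducible representations containing $\theta_-$ have the same sign.

Now let $\pi'\supseteq\theta'_-$ have the same endo-parameter. Conjugation by $\U(h)$ does not change signs, so we can assume that $\theta_-$ and $\theta'_-$ are intertwined by some $g\in G$. The element $\Phi_{\theta'_-}*g*\Phi_{\theta_-}$ of the Hecke algebra is then non-zero, so it acts non-trivially on some irreducible representation. That representation contains both characters. Hence $\varepsilon_c(\pi)=\varepsilon_c(\pi')$.

Case 2: $f_1\neq0$. We use induction on $\dim V$. By Theorem~\ref{thmEndo}, $(0,f_2)$ is an endo-parameter for a smaller space of the tower. Let $\varepsilon$ be its sign, given by Case 1. By \ref{thmBlocks}, \ref{thmLLC}(4) and induction, every non-cuspidal irreducible representation with endo-parameter $(f_1,f_2)$ has sign $\varepsilon$. The same argument covers all representations of $\SO(1,1)=\GL_1(F)$.

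So we can assume that $\pi$ is cuspidal and that \ref{propTypes}(2) applies. Take $\lambda=\kappa\otimes\mathrm{St}$, where $\mathrm{St}$ is the Steinberg representation of $K_\beta J_-/J_-$. Since $\mathrm{St}$ is not cuspidal, $\lambda$ occurs only in non-cuspidal representations, and $Z(\Phi_\lambda)=\varepsilon$ by \eqref{eqPos}. The character of $\mathrm{St}$ vanishes on all non-trivial elements of $p$-power order. So \eqref{eqSame} gives $Z(\Phi_{\theta_-})=\varepsilon$, and \eqref{eqPos} gives $\varepsilon_c(\pi)=\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmWild}]
By Theorem~\ref{thmRam} and Proposition~\ref{propSigns} the endo-parameter determines $\phi_\pi|_\cP$ and the signs. Conversely $\phi_\pi|_\cP$ determines $f$, and $f$ and $f_2$ together determine $f_1$. It remains to show that, for a given $f$, the signs determine $f_2$.

Let $c_1,\ldots,c_r$ be the non-null self-dual classes in the support of $f$. Let $\mathcal F$ be the set of all $f_2$ with the following properties:
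\begin{itemize}
\item $\dim_{an}f_2(c_i)\equiv f(c_i)\bmod2$ for all $i$;
\item $f_2$ is hyperbolic at all other non-null classes;
\item the traces add up to the class of $h$.
\end{itemize}
There are two choices at each $c_i$, and the type at the null class is then forced. So $|\mathcal F|=2^r$. Proposition~\ref{propSigns} defines a map $\mathcal F\to\{\pm1\}^r$. We show that it is surjective, and hence injective.

For each $i$ the tower carries an endo-parameter in which $c_i$ has multiplicity one, since the type at the null class can be adjusted. Take an irreducible representation with this endo-parameter, and let $\varphi_i$ be the $\varrho_{c_i}$-part of its parameter. By Theorem~\ref{thmRam} we have $\varphi_i|_\cP=\varrho_{c_i}$. So $\varphi_i$ is an irreducible (conjugate) self-dual representation of $\cW_F$. Put $\varphi_0=\mathbf 1$.

Let $\phi$ be a parameter of $G$ with $\phi|_\cP=\varrho(f)$, and write $[a]$ for the irreducible representation of $\mathrm{SL}_2(\mathbb C)$ of dimension $a$. We form
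\[\phi^+=\phi\oplus\bigoplus_{i=0}^r\varphi_i\boxtimes([a_i]\oplus[a_i+2]).\]
Here $a_i$ is chosen such that $\varphi_i\boxtimes[a_i]$ has the same sign of duality as $\phi$ and does not occur in $\phi$. Then $\phi^+$ is a parameter for a group of the tower. Each $\varrho_{c_i}$ has been added an even number of times, so all members of $\Pi_{\phi^+}$ have their $f_2$ in $\mathcal F$.

The component group of the centralizer of $\phi^+$ in the full isometry group is an $\mathbb F_2$-space. It has a basis indexed by the distinct irreducible summands with the sign of $\phi$. Among the basis vectors for the $\varphi_j\boxtimes[a_j]$, the element $z_{c_i}$ involves only the one with $j=i$, while $-1$ involves the one with $j=0$. So $z_{c_1},\ldots,z_{c_r},-1$ are linearly independent. There is thus a character which is trivial on $-1$ and has any prescribed values on the $z_{c_i}$. By \ref{thmLLC}(1) its restriction to $\pi_0(S_{\phi^+})$ comes from a representation. This proves the surjectivity.
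\end{proof}

\appendix
\section{Local components of automorphic representations}

In this section we produce adapted parameters for all $G$, in particular for quaternionic forms in characteristic zero, without assuming a local correspondence. We combine the usual global comparison of Plancherel measures (see \cite{Sh,GLo}) with Deligne's device of twisting by a global character.

Let $k$ be a global field. Let $\mathbf D$ be $k$, a quadratic extension or a quaternion algebra, and let $\mathbf G$ be the connected group of an $\epsilon$-hermitian space over $\mathbf D$. Suppose that these data localize to $(F_0,D,h)$ at the place $v$. Let $\Pi$ be a cuspidal automorphic representation of $\mathbf G$. A \emph{weak transfer} of $\Pi$ is an isobaric automorphic representation $\Pi'$ of $\GL_{N+\delta}$, over the centre of $\mathbf D$, whose Satake parameters are the standard images of those of $\Pi$ at almost all places. Over number fields weak transfers exist by~\cite{Shin}, given the twisted weighted fundamental lemma~\cite{HD}.

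\begin{proposition}\label{propGlobal}
The parameter $\phi$ of $\Pi'_v$ is adapted to $\Pi_v$. Hence $\phi|_\cP\cong\varrho(f)$, where $f$ is the lift of the endo-parameter of $\Pi_v$.
\end{proposition}

\begin{proof}
Let $\tau$ and $\chi_0$ be given. An unramified twist of $\tau$ only shifts $s$. So, by Poincar\'e series, we can assume that $\tau=T_v$ for a cuspidal automorphic representation $T$ of $\GL_m(\mathbf D)$ which is also cuspidal at some split place. Its Jacquet--Langlands transfer $T'$ is then cuspidal, and $T'_v$ has the parameter $\phi_\tau$, see~\cite{BR}.

Fix a global additive character and factorizations of the Tamagawa measures on the two unipotent radicals. At $v$ these choices change $\mu$ and $\Gamma$ only by constants independent of $\tau$. For every place $y$ define $\Gamma_y$ like $\Gamma$, using the Rankin--Selberg factors of $T'_y\times\Pi_y'^\vee$ and the Langlands--Shahidi factors of $(T'_y,R)$. Put $r_y(T)=\mu(s,T_y,\Pi_y)/\Gamma_y$. At $v$ these factors agree with the Galois factors up to roots of unity~\cite{He}.

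Let $\Sigma$ be a finite set of places, containing $v$ and the infinite places, outside which all data are unramified and the Satake parameters match. The two global intertwining operators are inverse to each other. The Gindikin--Karpelevich formula and the functional equations of the $L$-functions therefore give
\[\prod_{y\in\Sigma}r_y(T)=1 .\]
By the Grunwald--Wang theorem there is an id\`ele class character $\omega$ of $k$ of finite order with $\omega_v=\chi_0$ and $\omega_y=1$ at the other places of $\Sigma$. The product formula also holds for the twist $T\omega$, over a larger set $\Sigma'$. For $y\in\Sigma'\setminus\Sigma$ the group is unramified, and $T_y\omega_y\otimes\Pi_y$ is a subquotient of a principal series. There $\mu$ and $\Gamma_y$ factor over the roots, and they agree by the rank one formulas \cite[\S3]{Sh}, cf.~\cite{GLo}. So $r_y(T\omega)=1$ at these places. Comparing the two products gives $r_v(T\omega)=r_v(T)$. The last assertion is Theorem~\ref{thmRam}.
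\end{proof}

\begin{corollary}\label{corGL}
Suppose $F$ has characteristic $p$. Let $\pi$ be cuspidal irreducible, and let $f$ be the lift of its endo-parameter. Then the Genestier--Lafforgue parameter of $\pi$, composed with the standard representation, restricts to $\varrho(f)$ on $\cP$.
\end{corollary}

\begin{proof}
For $\SO(1,1)$ this is class field theory. Otherwise $\pi=\Pi_v$ for some cuspidal $\Pi$, see~\cite{GLo}. By L.~Lafforgue's theorem the standard image of V.~Lafforgue's global parameter of $\Pi$ defines a weak transfer $\Pi'$. By local-global compatibility~\cite{GeL}, the parameter of $\Pi'_v$ and that of $\pi$ have the same semisimplification, and so the same restriction to $\cP$. Now apply Proposition~\ref{propGlobal}.
\end{proof}

\end{document}
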